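\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\newenvironment{claim}{\refstepcounter{equation}\begin{trivlist}
\item[\hskip\labelsep\textup{(\theequation)}]}{\end{trivlist}}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Int}{\operatorname{int}}

\title{P\'olya's Inequality for the First Five Dirichlet Eigenvalues
of an Arbitrary Planar Open Set}
\author{Claude}
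\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Dirichlet Laplacian on an open set $\Omega\subset\bR^2$ of finite
area and prove P\'olya's conjectured inequality $\lambda_k|\Omega|>4\pi k$ for
all $k\le5$. Nothing is assumed about the boundary or the number of holes.

The principal case is $k=5$. Here the Borsuk--Ulam theorem forces the positive and
negative parts of some trial function either to split into four substantial pieces
or to form a large configuration in which one part surrounds the other.
Isoperimetric estimates show that each alternative takes too much area.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Let $\Omega\subset\bR^2$ be a non-empty open set of finite area $|\Omega|$ and let
$\lambda_1\le\lambda_2\le\dots$ be the eigenvalues of its Dirichlet Laplacian.
In 1954 G.~P\'olya~\cite{P1} conjectured that
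\begin{equation}\label{polya}
\lambda_k(\Omega)\,|\Omega|>4\pi k,\qquad k=1,2,\dots
\end{equation}
For $k=1$ and $k=2$ this follows from the Faber--Krahn and Krahn--Szeg\H{o}
inequalities, see A.~Henrot~\cite{H}. These give $\lambda_k|\Omega|\ge\pi j^2k$,
where $j=2.4048\ldots$ is the first positive zero of the Bessel function $J_0$.
As $2j^2<12$, they do not reach $k=3$.

The published results for $k\ge3$ either restrict the domain or lose a factor. To
the first group belong P\'olya's non-strict inequality for tiling
domains~\cite{P2}, the theorems of N.~Filonov, M.~Levitin, I.~Polterovich and
D.~Sher on discs and annuli~\cite{F1,F2}, and the recent theorem of Q.~Tang and
Z.~Wang~\cite{TW}, who proved \eqref{polya} for all bounded \emph{simply
connected} domains (see also M.~Baur~\cite{Ba}). In the second group are the bounds
$\lambda_k|\Omega|\ge 4\pi ck$ with $c=\frac12$ (P.~Li and
S.-T.~Yau~\cite{LY}), $c=0.5383\ldots$ (Y.~Wang and H.~Xie~\cite{WX}) and
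$c=\frac23$ (R.~Speciel~\cite{Sp}).

We prove \eqref{polya} up to $k=5$ with no restriction and no loss.

\begin{theorem}\label{main}
For every non-empty open set $\Omega\subset\bR^2$ of finite area
\begin{equation}\label{constants}
\lambda_k(\Omega)\,|\Omega|\ge\pi A_k,\qquad
A_3=12.05,\quad A_4=16.28,\quad A_5=20.003.
\end{equation}
Hence \eqref{polya} holds for all $k\le5$.
\end{theorem}

The conjecture for $k\ge6$ is not settled here.

The Krahn--Szeg\H{o} argument applies the Faber--Krahn inequality to each nodal
domain. It stops at $k=2$ because a higher eigenfunction may have only two nodal
domains. So instead of one eigenfunction we follow a whole sphere of trial
functions. If the area is small, the positive and negative parts of each of them
have few substantial pieces. Replacing the pieces by point masses and taking
moments we get an odd map which contradicts the Borsuk--Ulam theorem.

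The obstacle is that the point masses must depend continuously on the function, and
this breaks down when a positive piece closes into a ring around a negative one. A
thin ring has almost no area, so we have to cut the pieces at a level at which
rings are expensive while pieces are still large. For $k=4$ such a level excludes
rings altogether. For $k=5$ our estimates do not exclude them. They show, however,
that a ring can appear only when the number of pieces is not maximal, and then one
of the moments is free to be used for the ring.

Several of our tools are borrowed. Antipodal arguments on a sphere of
eigenfunctions, decomposed according to the topology of nodal domains, were used by
B.~S\'evennec~\cite{Se} to bound multiplicities. Detection of finitely many point
masses by moments is the subject of the theory of $k$-regular maps, see F.~Cohen and
D.~Handel~\cite{CH}. The differential inequality for areas of level sets is the one
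of G.~Talenti~\cite{T} and G.~Chiti~\cite{C}.

\subsection*{Plan of the article}

In section~\ref{s-prelim} we normalize the problem and single out the trial
functions whose two parts have equal energy.

Section~\ref{s-three} deals with $k=3$, where counting pieces is not enough. We cut
the plane into two half-planes, pass to one-dimensional operators on a half-line with
the Neumann condition, and show that $\Omega$ would have too long chords. The rest
of the article does not depend on this section.

In section~\ref{s-sub} we estimate from below the area of the support of a
subsolution, with and without a ring. In section~\ref{s-top} these estimates are
combined with the topological argument, which gives the cases $k=4$ and $k=5$.
Section~\ref{s-gen} explains where the method stops.

Appendix~\ref{s-app} collects the numerical inequalities. All of them can be checked
by hand.

\section{Preliminary discussion}\label{s-prelim}

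\subsection{Normalization}

All functions are real-valued and $f_\pm=\max(\pm f,0)$. We measure area in units of
$\pi$ and put
\begin{equation}
\alpha(S)=\pi^{-1}|S|,\qquad Q(f)=\int_{\bR^2}\bigl(|\nabla f|^2-f^2\bigr).
\end{equation}
The Faber--Krahn inequality takes the following form:

\begin{claim}\label{FK}
If $0\ne g\in H^1(\bR^2)$ and $Q(g)\le0$, then
$\alpha(\{g\ne0\})\ge j^2>\bar\alpha$, where $\bar\alpha:=5.783$.
\end{claim}

Suppose that \eqref{constants} fails for some $k\in\{3,4,5\}$. After a dilation
$\lambda_k(\Omega)<1$ and $\alpha(\Omega)<A_k$. We approximate the first $k$
eigenfunctions in $H^1$ by test functions and intersect $\Omega$ with a disc
containing their supports. Thus it suffices to bring the following assumption to a
contradiction:

\begin{claim}\label{hyp}
$\Omega$ is bounded, $\alpha(\Omega)<A_k$, and $Q$ is negative definite on a
$k$-dimensional space $E\subset C_0^\infty(\Omega)$.
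\end{claim}

\subsection{Balanced functions}

\begin{proposition}\label{p-BU}
Let $q(f)=\int_G(|\nabla f|^2-f^2)$, where $G$ is the plane or a half-plane. Let $q$
be negative definite on a space $F\subset C_0^\infty(\bR^2)$ of dimension $d\ge2$,
and let
\begin{equation}\label{Z}
Z=\{f\in F:\ \|f\|=1,\ q(f_+)=q(f_-)\},
\end{equation}
where $\|\cdot\|$ is the norm of $L^2(\bR^2)$. Then

\smallskip\noindent
\textup{(i)} $Z$ is compact and non-empty, $Z=-Z$, and $q(f_\pm)<0$ for $f\in Z$;

\smallskip\noindent
\textup{(ii)} every odd continuous map $Z\to\bR^{d-2}$ has a zero.
\end{proposition}

\begin{proof}
The map $f\mapsto f_+$ is continuous in $H^1$. So $q(f_+)-q(f_-)$ is an odd
continuous function on the unit sphere of $F$, and it must vanish somewhere. Since
$q(f_+)+q(f_-)=q(f)<0$, we get (i).

Given a map as in (ii), extend it continuously to the sphere and take the odd part of
the extension. Add $q(f_+)-q(f_-)$ as one more coordinate. The resulting odd map
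$S^{d-1}\to\bR^{d-1}$ has a zero by the Borsuk--Ulam theorem, and this zero lies
in~$Z$.
\end{proof}

\section{Third eigenvalue}\label{s-three}

In this section \eqref{hyp} is assumed with $k=3$.

\subsection{Choice of the half-planes}

Let $\ell_\omega(s)$ be the length of the intersection of $\Omega$ with the line
$\{z_1\cos\omega+z_2\sin\omega=s\}$. Passing to polar coordinates in $z-z'$ and using
the Riesz rearrangement inequality \cite[Theorem~3.7]{LL} we get
\begin{equation*}
\int_0^\pi\!\!\int_\bR\ell_\omega(s)^2\,ds\,d\omega
=\iint_{\Omega\times\Omega}\frac{dz\,dz'}{|z-z'|}
\le\frac{16\pi}{3}\,\alpha(\Omega)^{3/2};
\end{equation*}
the right-hand side is the value for the disc of the same area. Therefore there are
orthogonal coordinates $(x,y)$ in which $U(x)=\pi^{-1}|\{y:(x,y)\in\Omega\}|$
satisfies
\begin{equation}\label{chord}
\int_\bR U^2\,dx\le\frac{16}{3\pi^2}\,12.05^{3/2}<22.61.
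\end{equation}

Write $Q=Q_s^++Q_s^-$, where $Q_s^\pm$ is the integral over $\{\pm(x-s)>0\}$. Let
$I_\pm$ be the set of those $s$ for which $Q_s^\pm$ has at least two negative
eigenvalues on $E$. Both sets are open. They are non-empty because $\Omega$ is
bounded. They cover $\bR$ because the number of negative eigenvalues is subadditive
and equals $3$ for $Q$. Hence they intersect, and after a translation
$0\in I_+\cap I_-$.

Now apply proposition~\ref{p-BU}(i) with $d=2$ in each of the half-planes
$\{\pm x>0\}$. We obtain four non-negative Lipschitz functions, two on each
half-plane. Each has negative energy, and the sets where they are positive are
pairwise disjoint subsets of $\Omega$. By even reflection and \eqref{FK} each of these
sets has $\alpha>\bar\alpha/2$. So every one of the four functions $g$ satisfies
\begin{equation}\label{small}
\alpha(\{g>0\})<12.05-\tfrac32\bar\alpha<3.376.
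\end{equation}

\subsection{One-dimensional operator}

Let $g$ be one of the two functions on $\{x>0\}$. Fix $T$ with
$\Omega\subset\{|x|<T\}$ and put, for $0\le x\le T$,
\begin{equation}\label{uphi}
u(x)=\pi^{-1}|\{y:g(x,y)>0\}|+\varepsilon,\qquad
\varphi(x)=\Bigl(\int g(x,y)^2\,dy\Bigr)^{1/2}.
\end{equation}
Here $\varepsilon>0$ is so small that $\int_0^Tu\,dx<3.376$; this is possible by
\eqref{small}.

\begin{proposition}\label{p-phase}
There is a Lipschitz function $\vartheta:[0,T]\to(-\frac\pi2,\frac\pi2]$ such that
\begin{equation}\label{phase}
\vartheta(0)=0,\qquad\vartheta(T)=\frac\pi2,\qquad
\vartheta'\le1-\frac{\cos^2\vartheta}{u^2}\ \text{ a.e.},\qquad
\sin\vartheta\ge-0.3.
\end{equation}
\end{proposition}

\begin{proof}
The function $\varphi$ is Lipschitz, $\varphi(T)=0$, and
$\varphi'^2\le\int g_x^2\,dy$ a.e. The set $\{y:g(x,y)>0\}$ consists of intervals
shorter than $\pi u(x)$, so $\int g_y^2\,dy\ge u^{-2}\varphi^2$. Therefore
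\begin{equation}\label{1d}
\int_0^T\bigl(\varphi'^2+(u^{-2}-1)\varphi^2\bigr)\,dx\le Q_0^+(g)<0.
\end{equation}
Let $\psi''=(u^{-2}-1)\psi$, $\psi(0)=1$, $\psi'(0)=0$; the coefficient is bounded.
If $\psi$ were positive on $[0,T]$, the integral in \eqref{1d} would be equal to
$\int\psi^2((\varphi/\psi)')^2\,dx\ge0$. Hence $\psi$ has a first zero $T_0\le T$, and
$\psi'(T_0)<0$.

Take the Pr\"ufer angle $\vartheta=-\arctan(\psi'/\psi)$ on $[0,T_0)$ and put
$\vartheta=\frac\pi2$ on $[T_0,T]$. On the first interval
$\vartheta'=1-u^{-2}\cos^2\vartheta$, and on the second $\vartheta'=0$. This gives the
first three properties. Further, $c-c^3u^{-2}\le2u/(3\sqrt3)$ for all $c\ge0$.
Thus $(\sin\vartheta)'\le2u/(3\sqrt3)$ and
\[
1-\sin\vartheta(x)\le\frac{2}{3\sqrt3}\cdot3.376<1.3.\qedhere
\]
\end{proof}

\subsection{Two phases}

Let $u_1,u_2$ and $\vartheta_1,\vartheta_2$ correspond to the two functions on
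$\{x>0\}$.

\begin{proposition}\label{p-two}
$\displaystyle\int_0^T(u_1+u_2)^2\,dx>11.33$.
\end{proposition}

\begin{proof}
Put $\Theta=\max(\vartheta_1,\vartheta_2)$, $\theta=\min(\vartheta_1,\vartheta_2)$ and
\[
\gamma=\min\bigl(\cos\Theta,\sqrt{0.91}\bigr),\qquad c=\cos\theta.
\]
Then $c\ge\gamma$. Indeed, $c\ge\cos\Theta$ if $\theta\ge0$, and $c^2\ge0.91$ if
$\theta<0$, by the last property in \eqref{phase}. We claim that almost everywhere
\begin{equation}\label{pointwise}
10.7\,\gamma^2\Theta'+4c^2\theta'\le(u_1+u_2)^2.
\end{equation}
At almost every point we can number the phases so that $\Theta=\vartheta_1$,
$\Theta'=\vartheta_1'$, $\theta=\vartheta_2$, $\theta'=\vartheta_2'$. If $\gamma=0$,
the left-hand side is at most $4c^2(1-c^2u_2^{-2})\le u_2^2$. Otherwise write
$u_1=\gamma\xi$ and $u_2=c\eta$. By \eqref{phase} the left-hand side is at most
\[
\gamma^2\bigl[10.7(1-\xi^{-2})+4(1-\eta^{-2})\bigr]+4(c^2-\gamma^2)(1-\eta^{-2}).
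\]
By \eqref{holder} and the inequality $4(1-\eta^{-2})\le\eta^2$, this does not exceed
\[
\gamma^2(\xi+\eta)^2+(c^2-\gamma^2)\eta^2\le(\gamma\xi+c\eta)^2,
\]
which proves \eqref{pointwise}.

Both $\Theta$ and $\theta$ go from $0$ to $\frac\pi2$. So the integral of the
left-hand side of \eqref{pointwise} over $[0,T]$ equals
\[
10.7\int_0^{\pi/2}\min(\cos^2t,0.91)\,dt+\pi,
\]
which exceeds $11.33$ by \eqref{integral}.
\end{proof}

\subsection{Final result}

By \eqref{uphi} we have $u_1+u_2\le U+2\varepsilon$. Letting $\varepsilon\to0$ we get
$\int_0^\infty U^2\,dx\ge11.33$. The same holds for $x<0$. Hence
$\int_\bR U^2\,dx\ge22.66$, in contradiction with \eqref{chord}. This proves
theorem~\ref{main} for $k=3$.

\section{Area estimates for subsolutions}\label{s-sub}

\subsection{Basic properties}

Consider the class
\begin{equation}
\cW=\{w\in C_0^\infty(\bR^2):\ w\ge0,\ w\not\equiv0,\ -\Delta w\le w\}.
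\end{equation}
It is closed under addition and under multiplication by positive numbers.

\begin{proposition}\label{p-exist}
If $f\in C_0^\infty(\bR^2)$ and $Q(f_+)<0$, then there is $w\in\cW$ with
$\supp w\subset\{f>0\}$.
\end{proposition}

\begin{proof}
For small $\varepsilon>0$ we have $Q((f-\varepsilon)_+)<0$. So
$\lambda_1(D)<1$ for $D=\{f>\varepsilon\}$. Let $w_0\ge0$ be a first eigenfunction of
$D$, extended by zero. Take $0\le\chi\in C_0^\infty(\bR^2)$, test the equation with
$\chi\min(w_0/\eta,1)$, drop the non-negative term containing $|\nabla w_0|^2$ and let
$\eta\to+0$. We obtain $-\Delta w_0\le w_0$ in the sense of distributions on $\bR^2$.
A mollification of $w_0$ on a small scale is the required function.
\end{proof}

For $0<p<j^2$ put
\begin{equation}\label{mean}
M(p)=\frac{2J_1(\sqrt p)}{\sqrt p\,J_0(\sqrt p)}.
\end{equation}
This function is increasing and greater than $1$, see \eqref{ML}.

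\begin{proposition}\label{p-comp}
Let $w\in\cW$, $t\ge0$, and let $D$ be a connected component of $\{w>t\}$.

\smallskip\noindent
\textup{(i)} If $t=0$, then $\alpha(D)\ge j^2$.

\smallskip\noindent
\textup{(ii)} If $\alpha(D)\le p<j^2$, then $\int_Dw\le tM(p)|D|$.
\end{proposition}

\begin{proof}
Let $g=w-t$ in $D$ and $g=0$ elsewhere. Then $g\in H_0^1(D)$, and testing
$-\Delta w\le w$ with $g$ gives $Q(g)\le t\int g$. For $t=0$ we apply \eqref{FK}.

To prove (ii), let $B$ be the disc of radius $r=\alpha(D)^{1/2}<j$ centered at $0$.
The form $Q$ is positive definite on $H_0^1(B)$. The Schwarz rearrangement $g^*$
belongs to $H_0^1(B)$, and $Q(g^*)\le Q(g)$. The function $v=J_0(|z|)/J_0(r)-1$
vanishes on $\partial B$ and solves $-\Delta v-v=1$. By the Cauchy--Schwarz inequality
for $Q$ on $H^1_0(B)$,
\[
\Bigl(\int g\Bigr)^2=Q(v,g^*)^2\le Q(v)Q(g^*)\le t\int_Bv\,\int g.
\]
It remains to note that $\int_Bv=(M(r^2)-1)|D|$.
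\end{proof}

\subsection{Inner zone}

Fix $p\in(0,j^2)$ and a number $m\ge M(p)$. For $w\in\cW$ define
\begin{equation}\label{height}
h(w)=\sup\bigl\{t>0:\ \{w>t\}\text{ has a component $D$ with }\alpha(D)>p\bigr\}.
\end{equation}
A connected open set with $\alpha>p$ contains a compact connected set with
$\alpha>p$. Consequently $h(w)>0$, by proposition~\ref{p-comp}(i), and the supremum
is not attained. It is clear from the definition that
\begin{equation}\label{lip}
h(sw)=sh(w)\quad(s>0),\qquad |h(w)-h(\tilde w)|\le\sup|w-\tilde w|.
\end{equation}

We call $w$ \emph{normalized} if $h(w)=1$. Then all components of the inner zone
$\{w>1\}$ have $\alpha\le p$, and by proposition~\ref{p-comp}(ii) the integral of $w$
over this zone is at most $m$ times its area. Put
\begin{equation}
\tau=0.999,\qquad\mu(t)=\alpha(\{w>t\}),\qquad b=\mu(\tau).
\end{equation}
Since $w\le1$ outside of the inner zone and $\mu(1)\le b$, a normalized $w$ satisfies
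\begin{equation}\label{mass}
\frac1\pi\int_{\{w>t\}}w\le m\mu(1)+\mu(t)-\mu(1)\le(m-1)b+\mu(t),
\qquad0<t<\tau.
\end{equation}

\subsection{Boundary zone}

Let $w$ be normalized. We now estimate the area of the zone $\{0<w\le\tau\}$. By
Sard's theorem almost every $t\in(0,\tau)$ is a regular value. For such $t$ let
$L(t)$ be the length of $\{w=t\}$. We have
\[
\int_{\{w=t\}}|\nabla w|=-\int_{\{w>t\}}\Delta w\le\int_{\{w>t\}}w,\qquad
\int_{\{w=t\}}|\nabla w|^{-1}=-\pi\mu'(t).
\]
So the Cauchy--Schwarz inequality and \eqref{mass} give
\begin{equation}\label{ode}
-\mu'(t)\ge\frac{\pi^{-2}L(t)^2}{(m-1)b+\mu(t)}.
\end{equation}
Also $\mu(0)-b\ge\int_0^\tau(-\mu')\,dt$, because $\mu$ is monotone. By the
isoperimetric inequality $L^2\ge4\pi^2\mu$. As $\mu(t)\ge b$, the right-hand side of
\eqref{ode} is then at least $4/m$. Thus
\begin{equation}\label{plain}
\mu(0)\ge b+\frac{4\tau}{m}.
\end{equation}

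A ring gives more. By a \emph{polygon} we mean a simple closed polygonal curve
$\Gamma$, and $\Int\Gamma$ is the bounded component of its complement. We say that $w$
\emph{has a ring} if

\begin{claim}\label{ring}
there are a polygon $\Gamma\subset\{w>\tau\}$ and a connected open set
$S\subset\Int\Gamma$ such that $w=0$ on $S$ and $\alpha(S)\ge\bar\alpha$.
\end{claim}

Put
\begin{equation}
P(\mu)=\bigl(\sqrt{\mu+\bar\alpha}+\sqrt{\bar\alpha}\bigr)^2.
\end{equation}

\begin{proposition}\label{p-ring}
Let the numbers $0<b_0<a_0$ satisfy
\begin{gather}
(m-1)(a_0-2b_0)\le b_0,\label{cond1}\\
4\tau P(\mu)>(a_0-b_0)\bigl((m-1)b_0+\mu\bigr)
\qquad\text{for }\mu=b_0\text{ and for }\mu=a_0.\label{cond2}
\end{gather}
If $w$ is normalized, has a ring, and $b\ge b_0$, then $\mu(0)>a_0$.
\end{proposition}

\begin{proof}
Let $t\in(0,\tau)$ be a regular value and let $V$ be the component of $\{w<t\}$
containing $S$. It does not meet $\Gamma$, so it lies in $\Int\Gamma$. Its boundary
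consists of some of the closed curves forming $\{w=t\}$. The remaining curves bound the
set $\{w>t\}\cup\overline V$. We apply the isoperimetric inequality to these two
bounded sets. As $\alpha(V)\ge\bar\alpha$, the result is
\begin{equation}\label{isoring}
L(t)^2\ge4\pi^2P(\mu(t)).
\end{equation}

Assume that $\mu(0)\le a_0$. Then $b_0\le b\le\mu(t)\le a_0$. Since $P$ is concave,
\eqref{cond2} holds for all $\mu\in[b_0,a_0]$. For such $\mu$ and for $s\ge b_0$,
\[
\frac{d}{ds}\Bigl[(a_0-s)\bigl((m-1)s+\mu\bigr)\Bigr]=(m-1)(a_0-2s)-\mu\le0
\]
by \eqref{cond1}. So $b_0$ can be replaced by $b$ on the right of \eqref{cond2}. Now
\eqref{ode} and \eqref{isoring} give $-\mu'(t)>(a_0-b)/\tau$ almost everywhere on
$(0,\tau)$. Hence $\mu(0)>a_0$, contrary to the assumption.
\end{proof}

\subsection{Choice of the parameters}

From now on
\begin{equation}\label{param}
(p,m)=(4.8,\ 4.44)\ \text{ if }k=4,\qquad(p,m)=(4.38,\ 3.213)\ \text{ if }k=5.
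\end{equation}
In appendix~\ref{s-app} we check that $m\ge M(p)$, and that \eqref{cond1},
\eqref{cond2} hold for $(b_0,a_0)=(p,10.5)$ if $k=4$, and for $(p,10.003)$ and
$(2p,14.22)$ if $k=5$. Proposition~\ref{p-comp}(i), estimate \eqref{plain} and
proposition~\ref{p-ring} now yield

\begin{corollary}\label{c-table}
Let $w\in\cW$ be normalized and $\alpha(\{w>\tau\})\ge np$. Then $\alpha(\{w>0\})$ is
not less than the corresponding entry of the table:
\[
\begin{array}{c|ccc|cc}
&\multicolumn{3}{c|}{\text{any }w}&\multicolumn{2}{c}{w\text{ has a ring}}\\
&n\ge1&n\ge2&n\ge3&n\ge1&n\ge2\\\hline
k=4&5.783&10.5&&10.5&\\
k=5&5.783&10.003&14.38&10.003&14.22
\end{array}
\]
\end{corollary}

\section{Fourth and fifth eigenvalues}\label{s-top}

In this section \eqref{hyp} is assumed with $k=4$ or $k=5$, and $Z$ is the set
\eqref{Z} for $q=Q$ and $F=E$.

\subsection{A family of subsolutions}

For each $f\in Z$ proposition~\ref{p-exist} gives an element of $\cW$ supported in
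$\{f>0\}$. Its support is compact and $E$ is finite-dimensional, so the same element
serves all $\tilde f\in Z$ close to $f$. We glue finitely many of these elements by a
partition of unity on $Z$ and divide the sum by its height \eqref{height}. In view of
\eqref{lip} we obtain

\begin{claim}\label{family}
a family of normalized functions $w_f\in\cW$, $f\in Z$, continuous in the uniform
norm, with $\supp w_f\subset\{f>0\}$.
\end{claim}

The supports of $w_f$ and $w_{-f}$ are disjoint subsets of $\Omega$. Hence
\begin{equation}\label{budget}
\alpha(\{w_f>0\})+\alpha(\{w_{-f}>0\})<A_k.
\end{equation}

Next we discretize the parameter. Take $\delta\in(0,1)$ such that
$\sup|w_f-w_v|<\frac12(1-\tau)$ whenever $f,v\in Z$ and $\|f-v\|<\delta$. Take a finite
set $\cV=-\cV\subset Z$ such that the open balls of radius $\delta$ centered at its
points cover $Z$. Let $\cN$ be the nerve of this covering: a non-empty set
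$\sigma\subset\cV$ is a simplex of $\cN$ if

\begin{claim}\label{witness}
there is $f\in Z$ with $\|f-v\|<\delta$ for all $v\in\sigma$.
\end{claim}

We identify $\cN$ with its geometric realization. The map $v\mapsto-v$ induces an
involution of $\cN$, which we write as $y\mapsto-y$. Barycentric coordinates
proportional to $(\delta-\|f-v\|)_+$ define a continuous map
\begin{equation}\label{beta}
\beta:Z\to\cN,\qquad\beta(-f)=-\beta(f).
\end{equation}

Since $h(w_v)=1$, for each $v\in\cV$ we can choose a component $K_v$ of
$\{w_v>\frac12(1+\tau)\}$ with $\alpha(K_v)>p$. For a simplex $\sigma$ put
\begin{equation}
X_\sigma=\bigcup_{v\in\sigma}K_v,\qquad
n(\sigma)=\bigl\lfloor\alpha(X_\sigma)/p\bigr\rfloor\ge1.
\end{equation}
Both $X_\sigma$ and $n(\sigma)$ are non-decreasing in $\sigma$. Every component of
$X_\sigma$ contains some $K_v$, so there are at most $n(\sigma)$ components. If $f$ is
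as in \eqref{witness}, then by the choice of $\delta$
\begin{equation}\label{incl}
X_\sigma\subset\{w_f>\tau\},\qquad X_{-\sigma}\subset\{w_{-f}>\tau\}.
\end{equation}
In particular $X_\sigma\cap X_{-\sigma}=\emptyset$.

\subsection{Enclosing simplices}

For a bounded open set $X$ let $\widehat X$ be the union of $X$ and of the sets
$\Int\Gamma$ for all polygons $\Gamma\subset X$. We use standard facts of plane
topology \cite{N}: $\widehat X$ is obtained from $X$ by adding the bounded components
of its complement, and all components of the open set $\widehat X$ are simply
connected. Each of them contains a component of $X$. Thus

\begin{claim}\label{hull}
$\widehat X_\sigma$ is non-decreasing in $\sigma$ and has at most $n(\sigma)$
components, all of them contractible.
\end{claim}

Call $\sigma$ \emph{enclosing} if $\widehat X_\sigma\cap X_{-\sigma}\ne\emptyset$. A
simplex which has an enclosing face is itself enclosing. Therefore the simplices
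$\sigma$ such that neither $\sigma$ nor $-\sigma$ is enclosing form a subcomplex
$\cN_0=-\cN_0$.

\begin{proposition}\label{p-count}
\textup{(i)} Let $k=4$. Then $\cN_0=\cN$, and $n(\sigma)=1$ for all $\sigma$.

\smallskip\noindent
\textup{(ii)} Let $k=5$. Then $n(\sigma)+n(-\sigma)\le3$ for all $\sigma$. If $\sigma$
is enclosing, then $n(\sigma)=n(-\sigma)=1$ and $-\sigma$ is not enclosing.

\smallskip\noindent
\textup{(iii)} In both cases $\widehat X_\sigma\cap\widehat X_{-\sigma}=\emptyset$ for
all simplices $\sigma$ of $\cN_0$.
\end{proposition}

\begin{proof}
Take $f$ as in \eqref{witness}. By \eqref{incl}, corollary~\ref{c-table} applies to
$w_{\pm f}$ with $n=n(\pm\sigma)$.

If $\sigma$ is enclosing, then $w_f$ has a ring. Indeed, there is a polygon
$\Gamma\subset X_\sigma$ such that $\Int\Gamma$ contains a point of $X_{-\sigma}$. Let
$S$ be the component of $\{w_{-f}>0\}$ containing this point. Then $w_f=0$ on $S$, so
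$S$ does not meet $\Gamma$ and lies in $\Int\Gamma$. Finally
$\alpha(S)\ge\bar\alpha$ by proposition~\ref{p-comp}(i).

\smallskip\noindent
(i) If $n(\sigma)\ge2$ or $\sigma$ is enclosing, the sum in \eqref{budget} is at least
$10.5+5.783>A_4$, which is impossible.

\smallskip\noindent
(ii) In the four cases below the sum in \eqref{budget} is at least the number shown:
\begin{align*}
&n(\sigma)\ge3: &&14.38+5.783;\\
&n(\sigma)\ge2,\ n(-\sigma)\ge2: &&10.003+10.003;\\
&\sigma\text{ enclosing},\ n(-\sigma)\ge2: &&10.003+10.003;\\
&\sigma\text{ enclosing},\ n(\sigma)\ge2: &&14.22+5.783.
\end{align*}
None of these numbers is less than $A_5=20.003$, so none of the cases occurs. This
proves the statements about $n$.

Let $\sigma$ be enclosing. Then $X_\sigma$ and $X_{-\sigma}$ are connected, so
$X_{-\sigma}\subset\Int\Gamma$ for a polygon $\Gamma\subset X_\sigma$. If $-\sigma$ were
enclosing too, we would have $X_\sigma\subset\Int\Gamma'$ for a polygon
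$\Gamma'\subset X_{-\sigma}$. Each of the two polygons would then lie inside the other,
which is absurd.

\smallskip\noindent
(iii) A common point of $\widehat X_\sigma$ and $\widehat X_{-\sigma}$ belongs neither
to $X_\sigma$ nor to $X_{-\sigma}$, by the definition of $\cN_0$. So it lies inside two
disjoint polygons $\Gamma\subset X_\sigma$ and $\Gamma'\subset X_{-\sigma}$. One of them
is then inside the other, and $\sigma$ or $-\sigma$ is enclosing, a contradiction.
\end{proof}

\subsection{From sets to point masses}

Let $\cM_\sigma$ be the space of probability measures concentrated at no more than
$n(\sigma)$ points of $\widehat X_\sigma$, with the weak topology. All these measures
live in one fixed disc, and $\cM_\sigma$ is non-decreasing in $\sigma$.

The space $\cM_\sigma$ is contractible. Indeed, by \eqref{hull} there is a homotopy of
$\widehat X_\sigma$ which contracts each component, within itself, to a point. Pushing
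a measure forward does not increase the number of its atoms. So the homotopy deforms
$\cM_\sigma$, within itself, into the set of all probability measures on these points.
This set is convex, and it lies in $\cM_\sigma$ because there are at most $n(\sigma)$
points.

A continuous map from the boundary of a simplex to a contractible space extends to the
simplex. By induction on the dimension (this is the carrier lemma
\cite[Lemma~10.1]{Bj}) we get

\begin{proposition}\label{p-measure}
There is a weakly continuous family of probability measures $\nu_y$, $y\in\cN$, such
that $\nu_y\in\cM_\sigma$ whenever $y$ lies in the closed simplex $\sigma$.
\end{proposition}

By proposition~\ref{p-count}(iii),

\begin{claim}\label{disjoint}
the supports of $\nu_y$ and $\nu_{-y}$ are disjoint for all $y\in\cN_0$.
\end{claim}

\subsection{Final results}

\paragraph{Case $k=4$.}
By proposition~\ref{p-count}(i) and \eqref{disjoint}, for every $y\in\cN$ the measures
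$\nu_y$ and $\nu_{-y}$ are unit masses at two different points. So
\[
\Phi(y)=\int z\,d(\nu_y-\nu_{-y})(z)\in\bR^2
\]
is an odd continuous map without zeros. Then $\Phi\circ\beta:Z\to\bR^2$ contradicts
proposition~\ref{p-BU}(ii).

\paragraph{Case $k=5$.}
We construct an odd continuous map $\Phi:\cN\to\bR^3\setminus\{0\}$. On $\cN_0$ put
\begin{equation}\label{Phi}
\Phi(y)=\int\bigl(z_1,z_2,|z|^2\bigr)\,d(\nu_y-\nu_{-y})(z).
\end{equation}
By proposition~\ref{p-count}(ii) one of the two measures is a unit mass at some point
$\zeta$. If $\Phi(y)=0$, then $|z-\zeta|^2$ has zero integral with respect to the other
measure as well. The two measures then coincide, contrary to \eqref{disjoint}. So
$\Phi$ has no zeros on $\cN_0$.

We extend $\Phi$ to the enclosing simplices, by induction on the dimension, so that it
maps each of them, together with its boundary, into
\[
C=\bR^3\setminus\{(0,0,s):s\le0\}.
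\]
This set is star-shaped with respect to $(0,0,1)$ and hence contractible. So it is
enough to check that every proper face $\rho$ of an enclosing simplex $\sigma$ has
already been mapped into $C$.

By proposition~\ref{p-count}(ii) the simplex $-\sigma$ is not enclosing, and so neither
is its face $-\rho$. Thus either $\rho$ is enclosing, and the induction hypothesis
applies, or $\rho$ belongs to $\cN_0$. In the latter case
$n(\pm\rho)\le n(\pm\sigma)=1$. For $y\in\rho$ the measures $\nu_y$ and $\nu_{-y}$ are
then unit masses at different points. Hence the first two coordinates of \eqref{Phi}
do not both vanish, and $\Phi(y)\in C$.

The simplices which remain are $-\sigma$ with $\sigma$ enclosing. On them we put
$\Phi(y)=-\Phi(-y)$. Their faces are either of the same kind or belong to $\cN_0$,
where \eqref{Phi} is already odd, so the definitions agree. We have obtained an odd
continuous map $\Phi\circ\beta:Z\to\bR^3$ without zeros, again in contradiction with
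proposition~\ref{p-BU}(ii).

\medskip
Thus \eqref{hyp} is impossible for $k=3,4,5$, and theorem~\ref{main} is proved. \qed

\section{Generalizations}\label{s-gen}

\begin{remark}
The constants \eqref{constants} were chosen to keep the arithmetic short. We make no
claim that they are optimal. For instance, the disc, which is expected to minimize
$\lambda_3|\Omega|$ (see \cite{H}), gives approximately $14.68\pi$.
\end{remark}

For $k=6$ the assumption $\alpha(\Omega)\le24$ leaves room for four pieces, since
$4j^2<24$. Six dimensions are too few to force a fifth piece by topology alone: a
system of continuous functions on the plane which detects every non-zero signed measure
with at most four atoms has at least seven members \cite{CH}. So a metric argument is
needed again, as it was for $k=3$.

\begin{problem}
Combine the methods of sections~\ref{s-three} and~\ref{s-top} to prove \eqref{polya}
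for $k=6$ and $k=7$.
\end{problem}

\appendix
\section{Appendix: numerical inequalities}\label{s-app}

\subsection{Inequalities for the third eigenvalue}

Let $\xi,\eta>0$. By H\"older's inequality
\[
\frac{10.7}{\xi^2}+\frac4{\eta^2}\ge\frac{(10.7^{1/3}+4^{1/3})^3}{(\xi+\eta)^2}
\ge\frac{(2.2+1.587)^3}{(\xi+\eta)^2}\ge\frac{7.35^2}{(\xi+\eta)^2}
\ge14.7-(\xi+\eta)^2.
\]
In other words,
\begin{equation}\label{holder}
10.7(1-\xi^{-2})+4(1-\eta^{-2})\le(\xi+\eta)^2.
\end{equation}
Further, the substitution $s=\sin t$ gives
\begin{equation}\label{integral}
\int_0^{\pi/2}\min(\cos^2t,0.91)\,dt
=\frac\pi4-\int_0^{0.3}\frac{0.09-s^2}{\sqrt{1-s^2}}\,ds
\ge\frac\pi4-\frac{0.018}{0.95}>0.766,
\end{equation}
and $10.7\cdot0.766+\pi>11.33$.

\subsection{The function \texorpdfstring{$M(p)$}{M(p)}}

Let $j=j_1<j_2<\dots$ be the positive zeros of $J_0$. We use the tabulated bounds
$5.783<j_1^2<5.784$ and $j_2^2>30$. The logarithmic derivative of
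$J_0(r)=\prod_i(1-r^2/j_i^2)$ gives
\begin{equation}\label{ML}
M(p)=\sum_{i\ge1}\frac4{j_i^2-p},\qquad\sum_{i\ge1}\frac4{j_i^2}=1.
\end{equation}
Consequently
\[
M(p)\le\frac4{5.783-p}+\Bigl(1-\frac4{5.784}\Bigr)\frac{30}{30-p}.
\]
This yields $M(4.8)<4.070+0.368<4.44$ and $M(4.38)<2.8511+0.3612<3.213$, as required
in \eqref{param}.

\subsection{Conditions of the ring estimate}

Let $R(\mu)=(a_0-b_0)((m-1)b_0+\mu)$ be the right-hand side of \eqref{cond2}, and
recall that $4\tau=3.996$. The three cases used in corollary~\ref{c-table} are
\[
\begin{array}{ccc|cc|cc}
m&b_0&a_0&4\tau P(b_0)&R(b_0)&4\tau P(a_0)&R(a_0)\\\hline
4.44&4.8&10.5&>127&<122&>165&<154\\
3.213&4.38&10.003&>124&<80&>162&<111\\
3.213&8.76&14.22&>154.4&<153.7&>188&<184
\end{array}
\]
So \eqref{cond2} holds. The left-hand side of \eqref{cond1} is less than $3.1$ in the
first two cases and negative in the third, so \eqref{cond1} holds as well.

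The entries of corollary~\ref{c-table} which come from \eqref{plain} use
$4\tau/4.44=0.9$ and $4\tau/3.213>1.243$.

\end{document}
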